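\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\vd}{\nabla^{\mathtt v}}
\newcommand{\hd}{\nabla^{\mathtt h}}
\newcommand{\vdiv}{\operatorname{div}^{\mathtt v}}
\newcommand{\hdiv}{\operatorname{div}^{\mathtt h}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Wilson loops determine generic connections]{Wilson loops determine generic connections on Anosov manifolds}
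\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a unitary connection and a skew-Hermitian Higgs field on a closed Anosov manifold from the traces of their parallel transport along closed geodesics. In every dimension $d\geq3$ and every rank, we show that a generic pair is determined up to gauge among all pairs on all Hermitian bundles. No smallness or closeness assumption is made. The exceptional pairs form a set of infinite codimension and of probability zero. If the length spectrum is simple, it follows that the spectrum of the connection Laplacian determines a generic connection up to gauge and complex conjugation. On surfaces, uniqueness in this sense fails for every pair. The proof combines the Pestov identity with an obstruction carried by rapidly oscillating perturbations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

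Inverse problems for connections ask how much of a connection can be read from its parallel transport along geodesics. On manifolds with boundary the answer is often: everything, up to gauge. Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} proved this in all dimensions for negatively curved manifolds with strictly convex boundary. Other geometries are treated in \cite{PSUZ,PS,EG}.

Closed manifolds behave differently. The data come from closed geodesics, and there are inequivalent connections with the same data \cite{P1,CL1}. In negative curvature, \cite{GPSU} traces the difficulty to twisted conformal Killing tensors. These do not exist for a generic connection \cite{CL3}, but that fact does not settle uniqueness. The tensors in question take values in the bundle of homomorphisms between the two bundles being compared, so they depend on the unknown second connection, which cannot be assumed generic. Ceki\'c and Lefeuvre \cite{CL1} proved that uniqueness holds \emph{locally} near a generic connection.

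The purpose of this paper is to prove \emph{global} uniqueness for generic connections in all dimensions $d\geq3$. Only one of the two connections is assumed generic. The other is arbitrary, and so is the bundle that carries it. Negative curvature is not needed.

\subsection{Main results for Wilson loops}

Let $(M,g)$ be a smooth closed connected oriented Riemannian manifold of dimension $d$. We assume that it is \emph{Anosov}, that is, its geodesic flow on the unit sphere bundle $SM$ is an Anosov flow. All negatively curved manifolds have this property.

A \emph{pair} $p=(\nabla,\Phi)$ on a Hermitian bundle $\E\to M$ consists of a smooth unitary connection $\nabla$ and a smooth skew-Hermitian endomorphism $\Phi$, the Higgs field. Pairs $p$ on $\E$ and $p'$ on $\E'$ are \emph{gauge equivalent} if a smooth unitary isomorphism $Q:\E'\to\E$ satisfies $\nabla'=Q^{-1}\nabla Q$ and $\Phi'=Q^{-1}\Phi Q$. If $\gamma$ is an oriented closed geodesic with unit speed, the \emph{Wilson loop} $W_p(\gamma)$ is the trace of the monodromy of the equation
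\[
\nabla_{\dot\gamma}e+\Phi e=0 .
\]
We call $p$ \emph{rigid} if it has the following property.
\begin{quote}
If $p'$ is a pair on any Hermitian bundle over $M$, and $W_{p'}(\gamma)=W_p(\gamma)$ for all primitive closed geodesics $\gamma$, then $p'$ is gauge equivalent to $p$.
\end{quote}
For $d\geq3$, earlier uniqueness results cover the following situations:
\begin{itemize}
\item line bundles \cite{P1}, and the cases where both connections are sums of line bundle connections or both are flat \cite{CL1};
\item in negative curvature, comparison with the trivial pair in the absence of twisted conformal Killing tensors \cite[Theorem 9.2]{GPSU}, and two connections with small curvature \cite{CL1};
\item in negative curvature, bundles whose rank is small compared with $d$ \cite{CL2};
\item two connections that are both close to a given generic one \cite{CL1}.
\end{itemize}
Recall that a set is \emph{meagre} if it is a countable union of nowhere dense sets, and \emph{residual} if its complement is meagre.

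\begin{Theorem}\label{thm_main}
Let $(M,g)$ be a closed Anosov manifold of dimension $d\geq3$, let $\E$ be a Hermitian bundle over $M$, and let $\Phi$ be a skew-Hermitian Higgs field, possibly zero. The unitary connections $\nabla$ for which $(\nabla,\Phi)$ is rigid form a residual set in the $C^\infty$ topology.
\end{Theorem}

The hypothesis $d\geq3$ cannot be removed. On an oriented Anosov surface, the canonical bundle has nonzero degree and trivial holonomy along every closed geodesic. Tensoring with it changes the bundle and preserves the Wilson loops, so \emph{no} pair is rigid. There are also counterexamples on a fixed bundle \cite{P1}. Since the local theorem of \cite{CL1} does hold on surfaces, Theorem \ref{thm_main} is not a formal consequence of it.

Genericity cannot be removed either. On a hyperbolic $4$-manifold, the bundles $\Lambda^+$ and $\Lambda^-$ of self-dual and anti-self-dual forms have different Pontryagin classes. Their Levi-Civita connections have the same Wilson loops, because contraction with $v\in SM$ identifies both bundles with $v^\perp$; see \cite{CL1}.

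Theorem \ref{thm_main} is a special case of the next result. It allows smaller structure groups, families of pairs, and random connections. Fix the following data:
\begin{itemize}
\item a smooth real subbundle $\g$ of the skew-Hermitian endomorphisms of $\E$, such that $\g_x$ acts irreducibly on $\E_x$ for every $x$;
\item a nonempty open set $U\subset M$, which is arbitrary if $g$ has negative sectional curvature and equals $M$ otherwise.
\end{itemize}
For example, $\g$ may be the adjoint bundle of a $U(n)$, $SU(n)$ or $Sp(n)$ structure, or of an $SO(n)$ structure with $n\geq3$. Let $\mc A$ be the Fr\'echet space of smooth $\g$-valued $1$-forms that vanish on $M\setminus U$.

\begin{Theorem}\label{thm_family}
Let $(M,g)$ be a closed Anosov manifold of dimension $d\geq3$, and let $\E$, $\g$, $U$, $\mc A$ be as above. Let $(\nabla^y,\Phi^y)$, $y\in\R^k$, be a smooth family of pairs on $\E$, with $k\geq0$. Denote by $\mc B$ the set of $A\in\mc A$ such that $(\nabla^y+A,\Phi^y)$ fails to be rigid for at least one $y$.
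\begin{enumerate}
\item[(a)] The set $\mc B$ is meagre in $\mc A$.
\item[(b)] Let $a_1,a_2,\ldots\in\mc A$ span a subspace that is dense in $\mc A$ for the $L^2$ norm. Let $t_1,t_2,\ldots$ be independent real random variables with densities, such that $\sum t_ja_j$ converges in $\mc A$ almost surely. Then $\sum t_ja_j\notin\mc B$ almost surely.
\end{enumerate}
\end{Theorem}

Thus every finite-dimensional family can be moved entirely off the exceptional set by an arbitrarily small translation. This is the sense in which that set has infinite codimension. In negative curvature the translation can be supported in any given ball.

\subsection{Main result for the spectrum}

We say that the length spectrum is \emph{simple} if two closed geodesics of equal length, iterates included, must agree up to orientation and starting point. A hypothesis of this kind has been standard in inverse spectral theory since \cite{GK}. The connection Laplacian $\nabla^*\nabla$ has the same spectrum as that of the conjugate connection $\overline\nabla$ on $\overline\E$. For a generic connection, this and gauge equivalence are the only ambiguities.

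\begin{Theorem}\label{thm_spectrum}
Let $(M,g)$ be a closed Anosov manifold of dimension $d\geq3$ with simple length spectrum, and let $\E$ be a Hermitian bundle. There is a residual set of unitary connections $\nabla$ on $\E$ with the following property. Let $\nabla'$ be a unitary connection on any Hermitian bundle over $M$, and let $q,q'$ be smooth Hermitian potentials. If $\nabla^*\nabla+q$ and $(\nabla')^*\nabla'+q'$ have the same eigenvalues with multiplicities, then $\nabla'$ is gauge equivalent to $\nabla$ or to $\overline\nabla$.
\end{Theorem}

\medskip
\noindent{\bf Method.}
By the Liv\v sic theorem of \cite{CL1}, two pairs with the same Wilson loops are related by a unitary map $u(x,v)$ defined on $SM$. We must show that $u$ does not depend on $v$. Suppose that it does, and perturb the first connection by a $1$-form $a$. To keep the Wilson loops equal, the second pair must absorb the term $u^{-1}a(v)u$, although it can itself change only by an affine function of $v$.

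If $a$ oscillates rapidly with frequency $\xi$, the discrepancy has to vanish on the equator $\{v:\xi(v)=0\}$. When $d\geq3$ this equator contains circles, and the discrepancy does not vanish. This gives infinitely many constraints on $a$. On the other hand, the Pestov identity shows that the second pair has only finitely many degrees of freedom once the first is given. The theorem follows by counting dimensions.

The Pestov identity with a connection is taken from \cite{GPSU}, and its use on Anosov manifolds follows \cite{DS,PSU}. The finite-dimensional reduction is in the spirit of Smale's form of Sard's theorem \cite{Sm}. High-frequency perturbations, and the geometry of equators for $d\geq3$, were used in \cite{CL4} to prove generic injectivity of linear X-ray transforms. Here they are applied at an arbitrary nontrivial solution of the nonlinear problem.

\medskip
\noindent{\bf Open questions.}
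The argument leaves the following points undecided.
\begin{itemize}
\item Does the set of rigid pairs contain an open dense set? We have no bound on the second pair in terms of the first, and we obtain only a residual set.
\item Can $U$ be an arbitrary open set on every Anosov manifold?
\item Does the finite degree theorem \cite[Theorem 1.3]{GPSU} hold on all Anosov manifolds? This question from \cite{GPSU} is bypassed here, not answered.
\end{itemize}

\medskip
\noindent{\bf Structure of the paper.}
Section \ref{sec_intertwiners} restates the problem as a transport equation. Section \ref{sec_pestov} derives an $H^1$ estimate from the Pestov identity. Section \ref{sec_oscillating} constructs perturbations that cannot be absorbed, and Section \ref{sec_comparison} compares two nearby solutions of the nonlinear problem. Theorems \ref{thm_main} and \ref{thm_family} are proved in Section \ref{sec_generic}, and Theorem \ref{thm_spectrum} in Section \ref{sec_spectrum}.

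\section{Wilson loops and intertwiners}\label{sec_intertwiners}

In this section we fix notation and pass from closed geodesics to an equation on $SM$. From now on $(M,g)$ is Anosov and $d\geq3$.

Bundles over $M$ are pulled back to $SM$ without change of notation. A section $w$ over $SM$ has an expansion $w=\sum_{j\geq0}w_j$ in spherical harmonics on the fibres. Thus $w_0$ is the fibre average. We write $w_{\geq2}=\sum_{j\geq2}w_j$ and call $w$ \emph{affine} if $w_{\geq2}=0$.

Let $X$ be the geodesic vector field. The \emph{transport operator} of a pair $p=(\nabla,\Phi)$ is
\[
D_p=\X+\Phi,\qquad \X=\nabla_X .
\]
If $p$ and $\tilde p$ are pairs on the same bundle, we write $\tilde p-p$ for $D_{\tilde p}-D_p$. This is an affine section of $\End\E$ over $SM$, and its norms are taken on $SM$. In particular, a $1$-form $a$ is identified with the section $(x,v)\mapsto a_x(v)$. Bundles of homomorphisms carry the Hilbert--Schmidt product.

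An \emph{intertwiner} from a pair $p'$ on $\E'$ to a pair $p$ on $\E$ is a smooth family of unitary maps $u(x,v):\E'_x\to\E_x$ such that
\begin{equation}\label{eq_intertwine}
D_p\circ u=u\circ D_{p'} .
\end{equation}
It is \emph{trivial at $x$} if $u(x,\cdot)$ is constant, and \emph{trivial} if this holds for every $x$.

\begin{Theorem}[Ceki\'c--Lefeuvre {\cite[Theorem 1.3]{CL1}}]\label{thm_livsic}
Consider two Hermitian bundles with unitary connections over a closed manifold carrying a smooth transitive Anosov flow. If the holonomies along every primitive closed orbit have equal traces, then there is a smooth unitary isomorphism between the bundles that conjugates the parallel transports along the flow.
\end{Theorem}

An Anosov geodesic flow preserves volume and is therefore transitive. Let $\alpha$ be its contact form. Applying the theorem to the connections $\nabla+\Phi\,\alpha$ and $\nabla'+\Phi'\alpha$ over $SM$, we see that \emph{two pairs with the same Wilson loops admit an intertwiner}.

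\begin{Lemma}\label{lem_trivial}
Let $u$ be an intertwiner from $p'$ to $p$.
\begin{enumerate}
\item[(a)] If $u$ is trivial, then $p'$ and $p$ are gauge equivalent.
\item[(b)] If $u$ is trivial at every point of $U$, then $u$ is trivial.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), take the odd and even parts in $v$ of \eqref{eq_intertwine}.

In (b) there is nothing to prove unless the curvature is negative. Equation \eqref{eq_intertwine} says that $u$ is annihilated by the transport operator of the induced pair on $\Hom(\E',\E)$. We use two results of \cite{GPSU}. By Theorem 1.3 there, in negative curvature a smooth solution of such an equation has only finitely many nonzero components. Let $u_m$ be the last one. The component of degree $m+1$ of the equation reads $(\X u_m)_{m+1}=0$. By Theorem 1.4 there, a spherical harmonic of degree $m$ with this property is zero if it vanishes over a hypersurface of $M$. If $m\geq1$, then $u_m$ vanishes over $U$, which is a contradiction. Hence $m=0$.
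\end{proof}

\section{Pestov identity with a connection and a Higgs field}\label{sec_pestov}

In this section $(\nabla,\Phi)$ is a pair on an arbitrary Hermitian bundle $\mc F$, and $P=\X+\Phi$. We show that $P$ controls all first derivatives of a section, apart from those of its fibre average, even if the affine part of the source is unknown.

\subsection{Notation and known identities}
Let $N\to SM$ be the bundle with fibre $v^\perp$ at $(x,v)$. We write $\vd$ and $\hd$ for the vertical and horizontal covariant gradients, with values in $N\otimes\mc F$, and $-\vdiv$, $-\hdiv$ for their adjoints. The operators $\X$ and $P$ also act on sections of $N\otimes\mc F$. Let $R$ be the Jacobi operator on $N$. The $L^2$ product and norm on $SM$ are denoted by $(\cdot,\cdot)$ and $\norm{\cdot}$, and the $H^1$ norm is
\[
\norm w_1=\norm w+\norm{\X w}+\norm{\hd w}+\norm{\vd w}.
\]
We have $\norm{\vd w}^2=\sum_j j(j+d-2)\norm{w_j}^2$. The map $w\mapsto w_0$ is bounded on $H^1$.

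The following formulas are Lemma 3.2, Proposition 3.3 and the case $l=1$ of Lemma 3.7 in \cite{GPSU}:
\begin{gather}
\vd\X-\X\vd=\hd,\qquad \hdiv\vd-\vdiv\hd=(d-1)\X,\label{eq_comm}\\
\norm{\vd\X w}^2=\norm{\X\vd w}^2-(R\vd w,\vd w)-(Fw,\vd w)+(d-1)\norm{\X w}^2,\label{eq_pestov}\\
(\hd w,\vd\psi)=\big((d-1)\X w_0-(\X w_2)_1,\psi\big)\quad\text{if }\psi=\psi_1.\label{eq_degone}
\end{gather}
Here $F$ is a smooth bundle map determined by the curvature of $\nabla$. It is zero when $\nabla$ is flat.

\subsection{The index form}
For a smooth section $Z$ of $N\otimes\mc F$, put
\[
\mc I(Z)=\norm{PZ}^2-(RZ,Z).
\]The next lemma is a standard consequence of the Anosov property; compare \cite{DS,PSU}.

\begin{Lemma}\label{lem_index}
There is $c>0$ such that $\mc I(Z)\geq c\,(\norm{PZ}^2+\norm Z^2)$.
\end{Lemma}

\begin{proof}
The stable and unstable bundles are the graphs of two continuous symmetric endomorphisms $S^\pm$ of $N$. These are $C^1$ along the flow and satisfy $XS^\pm+(S^\pm)^2+R=0$, and $S^+-S^-$ is invertible everywhere \cite{K,Eb}. Since $\nabla$ is unitary and $\Phi$ is skew-Hermitian,
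\[
X\langle S^\pm Z,Z\rangle=\langle (XS^\pm)Z,Z\rangle+2\operatorname{Re}\langle S^\pm Z,PZ\rangle .
\]
Integration over $SM$ gives $\mc I(Z)=\norm{PZ-S^\pm Z}^2$ for both signs. Hence $\norm{(S^+-S^-)Z}\leq2\,\mc I(Z)^{1/2}$. This bounds $\norm Z$, and then $\norm{PZ}$.
\end{proof}

\subsection{An $H^1$ estimate}

\begin{Lemma}\label{lem_higgs}
For every smooth section $w$ of $\mc F$ over $SM$,
\[
\mc I(\vd w)=\norm{\vd Pw}^2-(d-1)\norm{Pw}^2+O(\norm w\,\norm w_1).
\]
\end{Lemma}

\begin{proof}
The field $\Phi$ commutes with $\vd$, so \eqref{eq_comm} gives
\[
\norm{\vd Pw}^2-\norm{P\vd w}^2=\norm{\vd\X w}^2-\norm{\X\vd w}^2+2\operatorname{Re}(\hd w,\Phi\vd w).
\]
Integrating by parts and using $\Phi^*=-\Phi$, we find
\begin{align*}
(\hd w,\Phi\vd w)&=-(\vdiv\hd w,\Phi w),\\
(\Phi\vd w,\hd w)&=(\hdiv\vd w,\Phi w)+(\vd w,(\hd\Phi)w).
\end{align*}
By \eqref{eq_comm} the sum of these is $(d-1)(\X w,\Phi w)+(\vd w,(\hd\Phi)w)$, which is $O(\norm w\,\norm w_1)$. The same bound holds for $(Fw,\vd w)$ and for $\norm{Pw}^2-\norm{\X w}^2$. Now apply \eqref{eq_pestov}.
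\end{proof}

\begin{Proposition}\label{prop_h1}
There is $C>0$ such that every smooth section $w$ of $\mc F$ over $SM$ satisfies
\[
\norm w_1\leq C\big(\norm{\vd(Pw)_{\geq2}}+\norm{w_0}_1+\norm w\big).
\]
\end{Proposition}

\begin{proof}
Put $E=\norm{\vd(Pw)_{\geq2}}+(\norm w\,\norm w_1)^{1/2}$, so that $\norm w\leq E$. The component of degree one cancels in $\norm{\vd Pw}^2-(d-1)\norm{Pw}^2$, and the component of degree zero has a negative coefficient. Lemmas \ref{lem_index} and \ref{lem_higgs} therefore give
\begin{equation}\label{eq_first}
\norm{\vd w}+\norm{P\vd w}+\norm{(Pw)_0}\leq CE .
\end{equation}
In particular $\norm{\X\vd w}\leq CE$.

It remains to bound $(Pw)_1=\X w_0+(\X w_2)_1+\Phi w_1$. If $\psi=\psi_1$, then \eqref{eq_comm} and \eqref{eq_degone} yield
\[
(\X\vd w,\vd\psi)=(d-1)\big((\X w)_1,\psi\big)-(\hd w,\vd\psi)=d\,\big((\X w_2)_1,\psi\big).
\]
Choosing $\psi=(\X w_2)_1$, we get $\norm{(\X w_2)_1}\leq\norm{\X\vd w}\leq CE$. Consequently
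\[
\norm{Pw}+\norm{\vd Pw}\leq C(E+\norm{w_0}_1).
\]
Since $\hd w=\vd Pw-P\vd w$, this and \eqref{eq_first} imply $\norm w_1\leq C(E+\norm{w_0}_1)$. Finally, absorb the factor $\norm w_1^{1/2}$ in $E$ by Young's inequality.
\end{proof}

\subsection{The determinant of an intertwiner}
We will also need the abelian case of the problem, which is known \cite{P1}. We include the short proof.

\begin{Lemma}\label{lem_det}
If $u$ is an intertwiner, then $\det u(x,v)$ is independent of $v$.
\end{Lemma}

\begin{proof}
The section $\det u$ of the line bundle $\Hom(\det\E',\det\E)$ has unit length and is annihilated by the induced transport operator. The fibres of $SM$ are simply connected. Hence $\det u=e^{iw}s$, where $w$ is a smooth real function with $w_0=0$ and $s$ is a smooth unit section over $M$. The transport equation shows that $Xw$ is affine. By \eqref{eq_pestov} for the trivial line bundle,
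\[
\mc I(\vd w)=\norm{\vd Xw}^2-(d-1)\norm{Xw}^2\leq0 .
\]
Lemma \ref{lem_index} gives $\vd w=0$, so $w=0$.
\end{proof}

\section{Oscillating perturbations}\label{sec_oscillating}

Throughout this section, $u$ is an intertwiner from a pair $p'$ on $\E'$ to a pair on $\E$, and we assume that it is nontrivial at some point $x_*\in U$. Let
\[
Pw=[D_{p'},w]
\]
be the induced transport operator on $\End\E'$. We construct arbitrarily many $1$-forms $a$ for which $Pw+u^{-1}au$ cannot be affine unless $w$ is large in $H^1$. The hypothesis $d\geq3$ enters in the first lemma.

\begin{Lemma}\label{lem_equator}
There exist a coordinate ball $O\Subset U$ around $x_*$, a smooth real function $\phi$ on $M$ with $d\phi\neq0$ on $\overline O$, and a form $a_*\in\mc A$ supported in $O$, such that
\[
b=u^{-1}a_*u
\]
does not agree with any affine function on the equator $\{v\in S_{x_*}M:d\phi(v)=0\}$.
\end{Lemma}

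\begin{proof}
For $\Xi\in\g_{x_*}$ put $T_\Xi(v)=u(x_*,v)^{-1}\,\Xi\,u(x_*,v)$. Suppose that every $T_\Xi$ is constant. Then $u(x_*,v')u(x_*,v)^{-1}$ commutes with $\g_{x_*}$ for all $v,v'$, so it is a scalar by Schur's lemma. Its determinant is $1$ by Lemma \ref{lem_det}. By connectedness of the sphere it is the identity, contrary to the choice of $x_*$.

Hence some $T=T_\Xi$ is nonconstant on some great circle $v=e_1\cos t+e_2\sin t$. If both $T\cos t$ and $T\sin t$ were affine on this circle, then $e^{it}T$ and $e^{-it}T$ would have Fourier modes only in $\{-1,0,1\}$. The modes of $T$ would then lie in $\{-2,-1,0\}\cap\{0,1,2\}=\{0\}$, which is false. So there is a real covector $\beta$ at $x_*$ such that $\beta(v)T(v)$ is not affine on the circle.

Since $d\geq3$, we can choose $\phi$ so that $d\phi_{x_*}$ is nonzero and annihilates $e_1$ and $e_2$. Take $O$ small, and let $a_*$ be a smooth $\g$-valued form with compact support in $O$ that equals $\beta\otimes\Xi$ at $x_*$.
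\end{proof}

We regard $\phi$ as a function on $SM$, so that $X\phi=d\phi(v)$.

\begin{Lemma}\label{lem_test}
For every $\sigma>0$ there is a smooth section $\psi$ of $\End\E'$, compactly supported over $O$, such that
\[
\psi=\psi_{\geq2},\qquad (b,\psi)=1,\qquad \norm{(X\phi)\psi}\leq\sigma .
\]
\end{Lemma}

\begin{proof}
If not, then $|(b,\psi)|\leq\sigma^{-1}\norm{(X\phi)\psi}$ for all smooth $\psi=\psi_{\geq2}$ compactly supported over $O$. By the Hahn--Banach and Riesz theorems, there is an $L^2$ section $\zeta$ over $O$ such that $(b,\psi)=((X\phi)\zeta,\psi)$ for all these $\psi$. Thus $f=b-(X\phi)\zeta$ is affine over $O$.

For almost every $x\in O$, the function $b(x,\cdot)-f(x,\cdot)$ is smooth on the sphere, and its quotient by $d\phi_x(v)$ is square integrable. It must therefore vanish on the equator $\{d\phi_x(v)=0\}$. So $b(x,\cdot)$ is affine on this equator for almost every $x$.

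Trivialize $\E'$ over $O$, and use an orthonormal frame whose last vector is parallel to the gradient of $\phi$. The condition just obtained then says that a function on $S^{d-2}$, depending continuously on $x$, belongs to a fixed finite-dimensional space. Hence it also holds at $x_*$. This contradicts Lemma \ref{lem_equator}.
\end{proof}

\begin{Proposition}\label{prop_obstruction}
Let $\mc D\subset\mc A$ be a subspace that is dense for the $L^2$ norm. For every $\kappa>0$ and every integer $J\geq1$, there exist a subspace $V\subset\mc D$ of dimension $J$ and a constant $C_V$ such that
\begin{equation}\label{eq_obstruction}
\norm a\leq\kappa\norm w_1+C_V\norm{(Pw+u^{-1}au)_{\geq2}}
\end{equation}
for all $a\in V$ and all smooth sections $w$ of $\End\E'$ over $SM$.
\end{Proposition}

\begin{proof}
Choose a smooth vector field $Y$ on $SM$ with $Y\phi=1$ over $O$, and a constant $C_Y>0$ with $\norm{\nabla_Yw}\leq C_Y\norm w_1$. Define $\sigma$ by $48\,C_Y\norm{a_*}\,\sigma=\kappa$, and take $\psi$ from Lemma \ref{lem_test}.

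Let $\theta$ be a real linear combination of $\cos t,\ldots,\cos Jt$, normalized so that $\theta^2$ has mean $1$. For $\lambda>0$ put
\[
a=\theta(\lambda\phi)\,a_*,\qquad \Psi=\theta(\lambda\phi)\,\psi .
\]
Then $a\in\mc A$ and $\Psi=\Psi_{\geq2}$. Since $d\phi\neq0$ on $\overline O$, the Riemann--Lebesgue lemma gives $\int\theta(\lambda\phi)^2G\to\int G$ as $\lambda\to\infty$, for every smooth function $G$ compactly supported over $O$. The convergence is uniform in $\theta$. For large $\lambda$ we therefore have
\begin{equation}\label{eq_RL}
\begin{gathered}
\tfrac12\norm{a_*}\leq\norm a\leq2\norm{a_*},\qquad |(u^{-1}au,\Psi)|\geq\tfrac12,\\
\norm\Psi\leq2\norm\psi,\qquad\norm{(X\phi)\Psi}\leq2\sigma .
\end{gathered}
\end{equation}

Write $P=(X\phi)\nabla_Y+P'$. Over $O$, the operator $P'$ differentiates along the vector field $X-(X\phi)Y$, which annihilates $\phi$. Hence
\[
(P'w,\Psi)=\big(w,\theta(\lambda\phi)(P')^*\psi\big).
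\]
If $\Theta$ is the primitive of $\theta$ with mean zero, then $\theta(\lambda\phi)=\lambda^{-1}Y(\Theta(\lambda\phi))$ over $O$. One integration by parts gives $|(P'w,\Psi)|\leq C\lambda^{-1}\norm w_1$, with $C$ independent of $\lambda$, $\theta$ and $w$. Thus, for large $\lambda$,
\[
|(Pw,\Psi)|\leq(2C_Y\sigma+C\lambda^{-1})\norm w_1\leq3C_Y\sigma\norm w_1 .
\]
Pairing $Pw+u^{-1}au$ with $\Psi$ and using \eqref{eq_RL}, we obtain
\[
\tfrac12\leq3C_Y\sigma\norm w_1+2\norm\psi\,\norm{(Pw+u^{-1}au)_{\geq2}} .
\]
Fix such a $\lambda$, and let $V_0$ be the span of the corresponding forms $a$. It has dimension $J$ by \eqref{eq_RL}. Multiply the last inequality by $4\norm{a_*}$ and set $C_0=8\norm{a_*}\norm\psi$. By homogeneity in $(a,w)$,
\[
\norm a\leq\frac\kappa4\norm w_1+C_0\norm{(Pw+u^{-1}au)_{\geq2}}\qquad\text{for all }a\in V_0 .
\]

Finally, choose a linear map $L:V_0\to\mc D$ with $\norm{La-a}\leq\delta\norm a$, where $\delta\leq\frac12$ and $C_0\delta\leq\frac12$. Then $L$ is injective, and
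\[
\norm{La}\leq2\norm a\leq\kappa\norm w_1+4C_0\norm{(Pw+u^{-1}(La)u)_{\geq2}} .
\]
The space $V=LV_0$ has the required property.
\end{proof}

\section{Comparison of two solutions}\label{sec_comparison}

We now turn to the nonlinear problem. Fix a Hermitian bundle $\E'$. Let $\mc S(\E')$ be the set of all $z=(p,u)$ such that $p$ is a pair on $\E$ and $u$ is an intertwiner, from some pair on $\E'$ to $p$, that is nontrivial at some point of $U$. With the distance
\[
\norm{\tilde p-p}_{C^0}+\norm{\tilde u-u}_{C^1},
\]
this is a separable metric space. The next proposition says that, locally, the pairs $p$ occurring in $\mc S(\E')$ lie in a Lipschitz set of arbitrarily large codimension.

\begin{Proposition}\label{prop_lipschitz}
Let $z_*\in\mc S(\E')$, let $k\geq0$, and let $\mc D\subset\mc A$ be a subspace that is dense for the $L^2$ norm. There exist an integer $\ell$, a neighbourhood $\mc N$ of $z_*$, a bounded map $\tau:\mc N\to\R^\ell$, a subspace $V\subset\mc D$ of dimension $\ell+k+1$, and a constant $C$ such that
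\begin{equation}\label{eq_lipschitz}
\norm{\tilde p-p}\leq C\big(\dist(\tilde p-p,V)+|\tau(\tilde z)-\tau(z)|\big)
\end{equation}
for all $z=(p,u)$ and $\tilde z=(\tilde p,\tilde u)$ in $\mc N$. The distance to $V$ is measured in $L^2(SM)$.
\end{Proposition}

\begin{proof}
Write $z_*=(p_*,u_*)$. Let $p_*'$ be the corresponding pair on $\E'$, and let $P=[D_{p_*'},\,\cdot\,]$. This is the transport operator of a pair on $\End\E'$, so Section \ref{sec_pestov} applies to it. We take $\mc N$ to be the ball of radius $\eps$ around $z_*$. In Steps 1 and 2, all constants depend only on $z_*$ and are uniform for small $\eps$.

\smallskip
\emph{Step 1: choice of gauge.}
Let $(p,u)\in\mc N$. The fibre average $m=(u_*^{-1}u)_0$ is $O(\eps)$-close to the identity in $C^1$. Hence $Q=m^{-1}(mm^*)^{1/2}$ is a smooth unitary endomorphism of $\E'$ over $M$, with $\norm{Q-\id}_{C^1}\leq C\eps$. The map $uQ$ is again an intertwiner, from some pair $p'$ on $\E'$ to $p$. Put
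\[
h=u_*^{-1}uQ,\qquad B=u_*^{-1}(p-p_*)u_*,\qquad f=p'-p_*' .
\]
Then $h$ is unitary, its average $h_0=(mm^*)^{1/2}$ is Hermitian, and $f$ is affine. The intertwining equations for $u_*$ and $uQ$ give
\begin{equation}\label{eq_h}
Ph+Bh=hf .
\end{equation}
We have $\norm{h-\id}_{C^1}+\norm B_{C^0}\leq C\eps$. Since $P\,\id=0$, equation \eqref{eq_h} also gives $\norm f_{C^0}\leq C\eps$. The vertical gradient of an affine section is bounded by a multiple of the section, both in $C^0$ and in $L^2$. Therefore
\begin{equation}\label{eq_small}
\norm{h-\id}_{C^1}+\norm B_{C^0}+\norm{\vd B}_{C^0}+\norm f_{C^0}+\norm{\vd f}_{C^0}\leq C\eps .
\end{equation}

\smallskip
\emph{Step 2: finitely many parameters.}
Let $\tilde h,\tilde B,\tilde f$ be the same objects for a second element $\tilde z\in\mc N$. Put
\[
\eta=\tilde h-h,\qquad \delta=\tilde p-p,\qquad \varphi=\tilde f-f .
\]
Subtracting the two equations \eqref{eq_h}, we obtain
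\begin{equation}\label{eq_eta}
P\eta+u_*^{-1}\delta\,u_*=\varphi+r,
\end{equation}
where
\[
r=(\tilde h-\id)\varphi+\eta f-(u_*^{-1}\delta\,u_*)(\tilde h-\id)-B\eta .
\]
Both $\delta$ and $\varphi$ are affine. By \eqref{eq_small},
\begin{equation}\label{eq_r}
\norm r+\norm{\vd r}\leq C\eps\,(\norm\varphi+\norm\delta+\norm\eta_1).
\end{equation}

The choice of gauge controls $\eta_0$. Indeed, unitarity of $h$ and $\tilde h$ gives $\tilde h^*\eta+\eta^*h=0$, that is,
\[
\eta+\eta^*=(\id-\tilde h^*)\eta+\eta^*(\id-h).
\]
The fibre average of the left side is $2\eta_0$, because $\eta_0$ is Hermitian. Hence
\begin{equation}\label{eq_average}
\norm{\eta_0}_1\leq C\eps\norm\eta_1 .
\end{equation}

Apply Proposition \ref{prop_h1} to $\eta$. The term $\varphi$ does not contribute to $(P\eta)_{\geq2}$, so
\[
\norm\eta_1\leq C\big(\norm\delta+\norm{\vd r}+\norm{\eta_0}_1+\norm\eta\big).
\]
Equation \eqref{eq_eta} also gives $\norm\varphi\leq C\norm\eta_1+\norm\delta+\norm r$. For small $\eps$ we can absorb the terms coming from \eqref{eq_r} and \eqref{eq_average}. This yields
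\[
\norm\eta_1+\norm\varphi\leq C_1(\norm\delta+\norm\eta).
\]
By Rellich's theorem there exist $\ell$ and a bounded real-linear map $\Lambda:L^2\to\R^\ell$, depending only on $z_*$, such that
\[
\norm w\leq\frac1{2C_1}\norm w_1+|\Lambda w|\qquad\text{for all }w\in H^1 .
\]
One may take the coefficients of $w$ along sufficiently many eigenfunctions of a Laplacian on $SM$. We conclude that
\begin{equation}\label{eq_fredholm}
\norm\eta_1+\norm\varphi\leq2C_1(\norm\delta+|\Lambda\eta|),\qquad
\norm r\leq C_2\,\eps\,(\norm\delta+|\Lambda\eta|).
\end{equation}
Define $\tau(z)=\Lambda h$. This map is bounded because $h$ is unitary, and $\Lambda\eta=\tau(\tilde z)-\tau(z)$.

\smallskip
\emph{Step 3: the constraints.}
Apply Proposition \ref{prop_obstruction} to $u_*$, with $\kappa=1/(8C_1)$ and $J=\ell+k+1$. This gives $V$ and $C_V$. Only now do we fix $\eps$, taking it so small that also $C_VC_2\eps\leq\frac14$.

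Let $a\in V$ be the point closest to $\delta$. By \eqref{eq_eta},
\[
(P\eta+u_*^{-1}au_*)_{\geq2}=\big(r-u_*^{-1}(\delta-a)u_*\big)_{\geq2}.
\]
Therefore \eqref{eq_obstruction} and \eqref{eq_fredholm} imply
\[
\norm a\leq\tfrac12(\norm\delta+|\Lambda\eta|)+C_V\norm{\delta-a}.
\]
Since $\norm\delta\leq\norm a+\norm{\delta-a}$, we obtain
\[
\norm\delta\leq|\Lambda\eta|+2(1+C_V)\dist(\delta,V),
\]
which is \eqref{eq_lipschitz}.
\end{proof}

\section{Generic uniqueness}\label{sec_generic}

We prove a slightly stronger statement than Theorem \ref{thm_family}, which will be needed in the next section. Call a pair $p$ \emph{strongly rigid} if every intertwiner from any pair to $p$ is trivial. By Theorem \ref{thm_livsic} and Lemma \ref{lem_trivial}(a), a strongly rigid pair is rigid.

\begin{Theorem}\label{thm_strong}
Theorem \ref{thm_family} holds with ``rigid'' replaced by ``strongly rigid''.
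\end{Theorem}

\begin{proof}
Write $p^y+A=(\nabla^y+A,\Phi^y)$. Let $\mc B'$ be the set of $A\in\mc A$ such that $p^y+A$ is not strongly rigid for some $y$. For (a) take $\mc D=\mc A$, and for (b) let $\mc D$ be the span of the $a_j$.

By Lemma \ref{lem_trivial}(b), if $A\in\mc B'$ then $(p^y+A,u)\in\mc S(\E')$ for some $y$, $u$ and $\E'$. There are only countably many Hermitian bundles $\E'$ over $M$, up to isomorphism. Each $\mc S(\E')$ is a separable metric space, so it is covered by countably many neighbourhoods $\mc N$ from Proposition \ref{prop_lipschitz}. We also cover $\R^k$ by countably many compact cubes $K$.

Fix one such $\mc N$, with its associated $\ell$, $\tau$, $V$, and one cube $K$. Let $G$ be the closure in $\mc A\times\R^{k+\ell}$ of the set
\[
\big\{(A,y,\tau(z)):A\in\mc A,\ y\in K,\ z=(p^y+A,u)\in\mc N\text{ for some }u\big\}.
\]
Let $Z$ be the projection of $G$ to $\mc A$. The last $k+\ell$ coordinates are bounded on $G$, so $Z$ is closed. The countably many sets $Z$ obtained in this way cover $\mc B'$.

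The map $y\mapsto p^y$ is Lipschitz from $K$ to $L^2$. Hence \eqref{eq_lipschitz} gives
\begin{equation}\label{eq_graph}
\norm{\tilde A-A}\leq C\big(\dist(\tilde A-A,V)+|\tilde s-s|\big)
\qquad\text{for }(A,s),(\tilde A,\tilde s)\in G,
\end{equation}
where the inequality passes to the closure by continuity. If $A$ and $\tilde A$ lie in the same translate of $V$, the distance term vanishes. The intersection of $Z$ with any translate of $V$ is thus a Lipschitz image of a subset of $\R^{k+\ell}$. Since $\dim V=k+\ell+1$, it follows that
\begin{equation}\label{eq_null}
Z\cap(A+V)\text{ has Lebesgue measure zero in }A+V\text{ for every }A\in\mc A .
\end{equation}

In particular, the closed set $Z$ has empty interior. This proves (a).

For (b), choose $n$ such that $V$ lies in the span $V_n$ of $a_1,\ldots,a_n$. By \eqref{eq_null} and Fubini's theorem, $Z$ meets every translate of $V_n$ in a null set. The law of $\sum_{j\leq n}t_ja_j$ is absolutely continuous on $V_n$, and this sum is independent of $\sum_{j>n}t_ja_j$. Conditioning on the latter shows that $\sum t_ja_j\in Z$ has probability zero. Taking the countable union proves (b).
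\end{proof}

This proves Theorem \ref{thm_family}. Theorem \ref{thm_main} is the case where $k=0$, $U=M$, and $\g$ is the bundle of all skew-Hermitian endomorphisms.

\section{Isospectral connections}\label{sec_spectrum}

In this final section the Higgs fields are zero. The spectrum gives only the real parts of the Wilson loops, and the following lemma lets us recover the rest.

\begin{Lemma}\label{lem_schur}
There is a residual set of unitary connections $\nabla$ on $\E$ such that $(\nabla,0)$ is strongly rigid and every smooth Hermitian endomorphism $H$ over $SM$ commuting with $\nabla_X$ is a constant multiple of the identity.
\end{Lemma}

\begin{proof}
Fix $x_0\in M$. Consider the connections whose curvature endomorphisms at $x_0$ generate the unital algebra $\End\E_{x_0}$. This condition is open. It is also dense: adding a form $A$ with $A(x_0)=0$ changes the curvature at $x_0$ by an arbitrary value of $dA(x_0)$, the curvature has at least three independent components, and two generic skew-Hermitian matrices generate the matrix algebra. Intersect this open dense set with the residual set of strongly rigid connections given by Theorem \ref{thm_strong}.

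Let $\nabla$ lie in the intersection, and let $H$ be as in the statement. For each real $t$, the map $e^{itH}$ is an intertwiner from $(\nabla,0)$ to itself, and so it is trivial. Thus $H$ is independent of $v$, and it is a parallel endomorphism of $\E$. It commutes with the curvature at $x_0$, so it is a scalar there, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spectrum}]
Take $\nabla$ as in Lemma \ref{lem_schur}, and let $\E'$ be the bundle carrying $\nabla'$. We use the Duistermaat--Guillemin trace formula \cite{DG}, in the form for vector bundles \cite{Gu,CL1}. On an Anosov manifold all closed geodesics are nondegenerate and have Morse index zero. The formula then says that the coefficient of the leading singularity of the wave trace of $\nabla^*\nabla+q$ at a length $L>0$ is a fixed nonzero multiple of
\[
\sum_{\operatorname{length}(\gamma)=L}\frac{L_\gamma^\sharp\,W_{(\nabla,0)}(\gamma)}{|\det(\id-\mc P_\gamma)|^{1/2}} .
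\]
Here $\gamma$ runs over oriented closed geodesics, $L^\sharp_\gamma$ is the primitive length, and $\mc P_\gamma$ is the linearized Poincar\'e map. The potential does not appear.

Since the length spectrum is simple, the sum has two terms, one for each orientation. They have the same weight and complex conjugate Wilson loops. The spectrum therefore determines $2\operatorname{Re}W_{(\nabla,0)}(\gamma)$, which is the Wilson loop of $\nabla\oplus\overline\nabla$.

By Theorem \ref{thm_livsic} there is an intertwiner from $\nabla'\oplus\overline{\nabla'}$ to $\nabla\oplus\overline\nabla$. In particular, $\E$ and $\E'$ have the same rank. At least one of its two blocks with values in $\E$ is not identically zero. Denote this block by $T:\E''\to\E$, where $\E''$ is $\E'$ or $\overline{\E'}$.

The endomorphism $TT^*$ is Hermitian and commutes with $\nabla_X$. By Lemma \ref{lem_schur}, $TT^*=c\,\id$ for a constant $c>0$. As the ranks agree, $c^{-1/2}T$ is unitary, and so it is an intertwiner. It is trivial because $\nabla$ is strongly rigid. By Lemma \ref{lem_trivial}(a), either $\nabla'$ or $\overline{\nabla'}$ is gauge equivalent to $\nabla$.
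\end{proof}

\begin{thebibliography}{PSUZ19}

\bibitem[CL25]{CL1} M. Ceki\'c and T. Lefeuvre, \emph{The holonomy inverse problem}, J. Eur. Math. Soc. 27 (2025).

\bibitem[CL22]{CL2} M. Ceki\'c and T. Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[CL20]{CL3} M. Ceki\'c and T. Lefeuvre, \emph{Generic dynamical properties of connections on vector bundles}, arXiv:2008.09191.

\bibitem[CL21]{CL4} M. Ceki\'c and T. Lefeuvre, \emph{Generic injectivity of the X-ray transform}, arXiv:2107.05119.

\bibitem[DS03]{DS} N. S. Dairbekov and V. A. Sharafutdinov, \emph{Some problems of integral geometry on Anosov manifolds}, Ergodic Theory Dynam. Systems 23 (2003), 59--74.

\bibitem[DG75]{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975), 39--79.

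\bibitem[Eb73]{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973), 437--463.

\bibitem[EG26]{EG} N. Eptaminitakis and H. Grebnev, \emph{The non-Abelian X-ray transform on simple asymptotically hyperbolic surfaces}, arXiv:2611.02264.

\bibitem[GPSU16]{GPSU} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016), 83--127; arXiv:1502.04720.

\bibitem[Gu77]{Gu} V. Guillemin, \emph{Lectures on spectral theory of elliptic operators}, Duke Math. J. 44 (1977), 485--517.

\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980), 301--312.

\bibitem[Kl74]{K} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.

\bibitem[Pa09]{P1} G. P. Paternain, \emph{Transparent connections over negatively curved surfaces}, J. Mod. Dyn. 3 (2009), 311--333.

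\bibitem[PS20]{PS} G. P. Paternain and M. Salo, \emph{The non-Abelian X-ray transform on surfaces}, arXiv:2006.02257.

\bibitem[PSU15]{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015), 305--362.

\bibitem[PSUZ19]{PSUZ} G. P. Paternain, M. Salo, G. Uhlmann and H. Zhou, \emph{The geodesic X-ray transform with matrix weights}, Amer. J. Math. 141 (2019), 1707--1750.

\bibitem[Sm65]{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965), 861--866.

\end{thebibliography}

\end{document}
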